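\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage[margin=28mm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\Sph}{\mathbb S}
\newcommand{\dd}{\mathrm d}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cJ}{\mathcal J}
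\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\PH}{\mathscr P}
\title[Obata rigidity for the $Q'$-curvature]
{Obata rigidity for the CR $Q'$-curvature\\ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 32V20; Secondary 53C25, 53C24, 35R03, 32A35}
\keywords{CR geometry, $Q'$-curvature, Sasaki--Einstein manifold,
Obata theorem, Liouville equation, Beckner--Onofri inequality}
\begin{document}

\begin{abstract}
We prove an Obata theorem for the $Q'$-curvature, the CR counterpart
of the critical $Q$-curvature. On a closed Sasaki--Einstein manifold
of any dimension $2n+1\ge3$, a pseudo-Einstein contact form is
Einstein as soon as the pluriharmonic projection of its $Q'$-curvature
is constant. No sign, symmetry, or minimality assumption is made.
On the sphere, this classifies all critical points of the
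Beckner--Onofri functional of Branson, Fontana, and Morpurgo, and all
finite-mass solutions of the integral Liouville equation on the
Heisenberg group. We also prove the CR analogue of the Chang--Yang
conjecture in every dimension: the mean field equation
$\tau\cP u+1=\Pi(e^u)$ on the sphere has only the zero solution when
$\tau\ge1/2$ and $\tau\ne1$. The threshold $1/2$ is sharp.
The main tool is a sharp multiplication inequality for holomorphic
functions on K\"ahler cones of nonnegative Ricci curvature.
\end{abstract}
\maketitle

\section{Introduction}

Obata~\cite{Obata71} showed that constant scalar curvature singles
out the Einstein metrics in the conformal class of a closed Einstein
manifold. V\'etois~\cite{Vetois} proved the same for the fourth-order
$Q$-curvature in positive Einstein classes. After work of
Case~\cite{Case} and Li--Wei~\cite{LiWei}, Wu~\cite{Wu} found the sharp
lower threshold for rigidity of $Q+a\sigma_2$ under nonnegative scalar
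curvature, and Lin--Wu~\cite{LinWu} treated the sixth-order
$Q$-curvature. On the round sphere, the method of moving planes
classifies metrics of constant critical $Q$-curvature in all
dimensions~\cite{CY97,Lin,WeiXu}.

In CR geometry that method has not been available without extra
symmetry, so an argument of Obata type is needed already on the
sphere. Jerison--Lee~\cite{JL} found one for the Webster scalar
curvature, and Wang~\cite{Wang} extended it to closed Einstein
pseudohermitian manifolds. For the other CR covariant operators on
the sphere, the sharp inequalities and their extremals were found by
Branson--Fontana--Morpurgo~\cite{BFM} at the critical order and by
Frank--Lieb~\cite{FL} below it. Both proofs use the second variation
at an extremal, and they do not apply to arbitrary solutions of the
Euler--Lagrange equation. To our knowledge, the classification of
solutions at the critical order has been open in every dimension,
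including on $\Sph^3$.

We solve this problem in all dimensions, on the sphere and on every
closed Sasaki--Einstein manifold. The relevant curvature is the
$Q'$-curvature of Case--Yang~\cite{CaseYang} and
Hirachi~\cite{Hirachi}. In dimension $2n+1$ it has order $2n+2$.

To state the results, let $(M^{2n+1},g)$, $n\ge1$, be a closed
connected Sasakian manifold with contact form $\theta_0$ and unit
Reeb field $\xi$. Thus the cone $\dd r^2+r^2g$ is K\"ahler.
The manifold is \emph{Sasaki--Einstein} if $\Ric_g=2n\,g$. Up to
scale, this means that $\theta_0$ has zero torsion and that its
Webster--Ricci tensor is a positive constant multiple of the Levi
form. Let $\PH$ be the space of smooth real CR pluriharmonic
functions, that is, local real parts of CR functions. Let $\Pi$ be
the orthogonal projection onto its closure in $L^2(M,g)$. Set
\begin{equation}\label{intro:P}
 m\coloneqq n+1,\qquad
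 \cL\coloneqq-\frac1{2n}(\Delta_g-\xi^2),\qquad
 \cP\coloneqq\frac1{m!}\,\cL(\cL+1)\cdots(\cL+n).
\end{equation}
Integrals over $M$ are taken with respect to the Riemannian measure
normalized to have mass one, unless another measure is displayed.

The $Q'$-curvature is defined for pseudo-Einstein contact forms.
On a Sasaki--Einstein manifold, these are exactly the forms
$\theta=e^\Upsilon\theta_0$ with $\Upsilon\in\PH$;
see~\cite{Lee,CaseYang}. Since $\Upsilon$ ranges only over $\PH$,
the variational equation prescribes only the pluriharmonic part of
$Q'_\theta$; see Case--Hsiao--Yang~\cite{CHY}. We say that $\theta$
has \emph{constant projected $Q'$-curvature} if, for some constant
$\Lambda$,
\begin{equation}\label{intro:constant}
 \int_M(Q'_\theta-\Lambda)\,v\;\theta\wedge(\dd\theta)^n=0
 \qquad\text{for all }v\in\PH.
\end{equation}
This holds, in particular, when $Q'_\theta$ is constant.

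\begin{maintheorem}[Rigidity]\label{main:rigidity}
Let $M^{2n+1}$, $n\ge1$, be a closed connected Sasaki--Einstein
manifold with contact form $\theta_0$. Let $\theta$ be a
pseudo-Einstein contact form with constant projected $Q'$-curvature.
Then $\theta=c\,\theta_0$ for a constant $c>0$, unless $M$ is the
standard sphere. On the sphere, $\theta=c\,\Phi^*\theta_0$ for a
CR automorphism $\Phi$.
\end{maintheorem}

The proof also gives the sharp Beckner--Onofri inequality on every
such manifold (Corollary~\ref{rig:onofri}) and a Liouville theorem
on the Heisenberg group (Corollary~\ref{rig:heisenberg}).

Condition~\eqref{intro:constant} is the case $\tau=1$ of the
mean field equation
\begin{equation}\label{intro:equation}
 \tau\,\cP u+1=\Pi(e^u),\qquad u\in\PH.
\end{equation}
Up to additive constants, its solutions are the critical points of
\begin{equation}\label{intro:J}
 \cJ_\tau(u)\coloneqq\tau E(u)+\int u-\log\int e^u,
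 \qquad E(u)\coloneqq\frac12\int u\,\cP u.
\end{equation}
On the sphere, rigidity persists well below the geometric value
$\tau=1$.

\begin{maintheorem}[The threshold on the sphere]\label{main:threshold}
Let $M=\Sph^{2n+1}\subset\C^{n+1}$, $n\ge1$.
If $\tau\ge1/2$ and $\tau\ne1$, then $u=0$ is the only solution
of~\eqref{intro:equation}. Moreover,
\begin{equation}\label{intro:aubin}
 \log\int e^u\le\frac14\int u\,\cP u+\int u
 \qquad\text{whenever }u\in\PH\text{ and }\int\zeta\,e^{u(\zeta)}=0.
\end{equation}
Equality holds only for constant $u$.
\end{maintheorem}

Neither assertion survives a decrease of the constant.

\begin{maintheorem}[Sharpness]\label{main:sharpness}
Let $M=\Sph^{2n+1}$, $n\ge1$. For $0<\tau<1/2$, the functional
$\cJ_\tau$ is unbounded below under the constraint
in~\eqref{intro:aubin}. For almost every
$\tau\in\bigl(\frac1{n+2},\frac12\bigr)$,
equation~\eqref{intro:equation} has a nonconstant smooth solution
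with $u(-\zeta)=u(\zeta)$.
\end{maintheorem}

\subsection{The rigidity mechanism}
Write $e^u=|f|^2$ with $f$ a CR function. We compare two nonnegative
quantities. The first, $\cX$, is the mean weight of $f$ under the
Reeb flow, divided by $m$. The second, $\cY$, is a squared negative
Sobolev norm of $\Pi(e^u)-1$. Testing~\eqref{intro:equation} against
$\cL u$ gives $\cY=\tau\cX$.

On the other hand, Proposition~\ref{id:main} shows that
$\cY\le\cX$ for every $u$, with no equation imposed, and determines
when equality holds. Thus every solution with $\tau=1$ is an
extremal of this auxiliary inequality, whether or not it minimizes
$\cJ_1$. On the sphere, the constraint in~\eqref{intro:aubin}
improves the inequality by a factor greater than two. This explains
the threshold in Theorem~\ref{main:threshold}.

\subsection{Earlier rigidity results}
The Obata arguments of~\cite{JL,Vetois,Case,Wu,LinWu} rest on
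divergence identities adapted to an equation of a fixed order.
Our starting point was the scheme of Wu~\cite{Wu}: derive a relation
valid for all conformal factors, and let the equation enter only
at the end. The relation used here is nonlocal, and its form does
not depend on the order of the equation.

Theorem~\ref{main:threshold} is the CR form of a conjecture of
Chang--Yang~\cite{CY87} on $\Sph^2$, proved by
Gui--Moradifam~\cite{GM}. For higher-dimensional round spheres,
see the recent papers~\cite{GLWY,GHLWXY}. On the circle, which
corresponds to $n=0$, inequality~\eqref{intro:aubin} is due to
Osgood--Phillips--Sarnak~\cite{OPS}; see also Widom~\cite{Widom}.

Our method depends on the factorization $e^u=|f|^2$. It does not
classify the solutions of the noncritical equations in~\cite{FL}.

\subsection{Related methods}
On the circle, $\cY\le\cX$ is an inequality of
G\'erard--Grellier~\cite{GG}. A link between Hardy-space equations
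and the one-dimensional Liouville equation appears in
Ahrend--Lenzmann~\cite{AL}. On the unit ball of $\C^m$, our
multiplication inequality is due to Burbea~\cite{Burbea}, and it
follows from the explicit reproducing kernels. No such kernels are
available on a general cone. We use instead the holomorphic
hypercontractivity of Janson~\cite{Janson}, proved by the method of
Carlen~\cite{Carlen} and Gross~\cite{Gross99}.
Deducing one sharp inequality from another along a diffusion, as in
Corollary~\ref{rig:onofri}, follows Carlen--Carrillo--Loss~\cite{CCL}.
The solutions in Theorem~\ref{main:sharpness} come from the mountain
pass scheme of Struwe--Tarantello~\cite{ST}.

\medskip\noindent\textbf{Organization of the paper.}
Section~\ref{sec:inequalities} proves the multiplication inequality
and the comparison $\cY\le\cX$. Section~\ref{sec:rigidity} derives
Theorem~\ref{main:rigidity} and its corollaries.
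Sections~\ref{sec:threshold} and~\ref{sec:sharpness} prove
Theorems~\ref{main:threshold} and~\ref{main:sharpness}.

\section{Holomorphic inequalities on K\"ahler cones}\label{sec:inequalities}

\subsection{Notation and conventions}
In this section, $M^{2n+1}$ is closed, connected, and Sasakian, and
we assume only that $\Ric_g\ge2n\,g$. The cone
$\mathcal C=(0,\infty)\times M$ has complex dimension $m$.
We write $\langle f,h\rangle=\int f\bar h$ and
$\|f\|^2=\langle f,f\rangle$. For $b>0$ and real $\lambda\ge0$, put
\[
 (b)_\lambda\coloneqq\frac{\Gamma(b+\lambda)}{\Gamma(b)},\qquad
 N(\lambda)\coloneqq\frac{(m)_\lambda}{(1)_\lambda}
 =\frac{(\lambda+1)\cdots(\lambda+n)}{n!}.
\]
For $s>0$, let $\gamma_s$ be the probability measure on $\mathcal C$
proportional to $e^{-sr^2}$ times the volume measure. Then
\begin{equation}\label{id:moments}
 \int_{\mathcal C}r^{2\lambda}\,\dd\gamma_s=(m)_\lambda s^{-\lambda}.
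\end{equation}

\subsection{Classical facts used below}
Let $D\coloneqq-i\xi$. The operator $-\Delta_g-D(D+2n)$ is a positive
multiple of the Kohn Laplacian $\bar\partial_b^*\bar\partial_b$,
so its smooth kernel consists of the CR functions. Since $\xi$ is
Killing, $D$ and $\Delta_g$ have a common orthonormal basis of
eigenfunctions. Hence a smooth CR function has an orthogonal
expansion
\begin{equation}\label{id:expansion}
 f=\sum_\lambda f_\lambda,\qquad
 f_\lambda\in\cO_\lambda\coloneqq
 \{h:\bar\partial_bh=0,\ Dh=\lambda h\},
\end{equation}
and $-\Delta_g=\lambda(\lambda+2n)$ on $\cO_\lambda$. The weights
$\lambda$ form a discrete set, and the series converges absolutely
in every $C^k$ norm. We have
$\cO_\lambda\cO_\nu\subset\cO_{\lambda+\nu}$. The map
$h\mapsto r^\lambda h$ identifies $\cO_\lambda$ with the holomorphic
functions on $\mathcal C$ that are homogeneous of degree $\lambda$.

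By~\eqref{intro:P}, on both $\cO_\lambda$ and
$\overline{\cO_\lambda}$,
\begin{equation}\label{id:spectrum}
 \cL=\lambda,\qquad \cP=\frac\lambda mN(\lambda).
\end{equation}
Since $\cL\ge0$, all weights are nonnegative, and $\cO_0=\C$.
The Lichnerowicz--Obata theorem~\cite{Obata62} says that the first
positive eigenvalue of $-\Delta_g$ is at least $2n+1$, with equality
only on the round sphere. In that case the K\"ahler cone is
$\C^m\setminus\{0\}$. Therefore, as observed in~\cite{GMSY},
\begin{equation}\label{id:gap}
 \text{nonzero weights satisfy }\lambda\ge1,\qquad
 \cO_1\ne0\text{ only on the standard sphere}.
\end{equation}

Locally, $u\in\PH$ equals $\varphi+\bar\varphi$ for a CR function
$\varphi$, unique up to an imaginary constant. Positive Ricci
curvature gives $H^1(M;\R)=0$, so $\varphi$ can be chosen globally.
Thus $\Pi$ is the projection onto the closed span of the spaces
$\cO_\lambda$ and $\overline{\cO_\lambda}$.

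We also need the logarithmic Sobolev inequality on the cone. Write
$\Ent_\gamma(\rho)=\int\rho\log\rho\,\dd\gamma
-\int\rho\,\dd\gamma\,\log\int\rho\,\dd\gamma$.
A locally Lipschitz function $\psi$ on $\mathcal C$ has
\emph{exponential growth} if $|\psi|+|\nabla\psi|\le Ae^{Ar}$
for some $A$.

\begin{lemma}\label{id:lsi}
If $\psi\ge0$ has exponential growth and $s>0$, then
\[
 \Ent_{\gamma_s}(\psi^2)\le\frac1s\int_{\mathcal C}|\nabla\psi|^2\,\dd\gamma_s.
\]
\end{lemma}
\begin{proof}
Since $2m>2$, cutting off near the vertex and near infinity reduces
the claim to compactly supported $\psi$. For each $r$, let
$\psi^*(r,\cdot)$ be the function on $\Sph^{2n+1}$ that is symmetric
and nonincreasing about a fixed pole and has the same distribution
as $\psi(r,\cdot)$, for the normalized measures. The L\'evy--Gromov
isoperimetric inequality and the coarea formula give
\[
 \int_{\Sph^{2n+1}}|\nabla\psi^*(r,\cdot)|^2
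 \le\int_M|\nabla\psi(r,\cdot)|^2;
\]
see~\cite{BerardMeyer}. Rearrangement does not increase $L^2$
distances. Difference quotients therefore give
$\|\partial_r\psi^*(r,\cdot)\|\le\|\partial_r\psi(r,\cdot)\|$
for almost every $r$. So $\psi^*\in H^1(\R^{2m})$ has the same
Gaussian entropy as $\psi$ and no larger Gaussian energy.
On $\R^{2m}$, the inequality is Gross's theorem~\cite{Gross75}.
\end{proof}

\subsection{A sharp multiplication inequality}
We first adapt Carlen's argument~\cite{Carlen} to the cone.

\begin{lemma}[Hypercontractivity]\label{id:hyper}
Let $F$ be holomorphic on $\mathcal C$ with exponential growth.
For $s>0$ and $p\ge1$,
\[
 \Bigl(\int_{\mathcal C}|F|^{2p}\,\dd\gamma_{ps}\Bigr)^{1/p}
 \le\int_{\mathcal C}|F|^2\,\dd\gamma_s.
\]
\end{lemma}
\begin{proof}
Assume $F\not\equiv0$. Set $\psi=|F|^p$, $\sigma=ps$, and
$Z(p)=\int\psi^2\,\dd\gamma_\sigma$. The density of $\gamma_\sigma$
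is a fixed multiple of $\sigma^me^{-\sigma r^2}$, so
\begin{equation}\label{id:p-derivative}
 p^2Z\,\frac{\dd}{\dd p}\frac{\log Z}p
 =\Ent_{\gamma_\sigma}(\psi^2)
  -\int_{\mathcal C}(\sigma r^2-m)\psi^2\,\dd\gamma_\sigma.
\end{equation}
The function $\psi^2$ is $C^2$. Because the cone is K\"ahler,
$\log|F|$ is harmonic off the zero set of $F$, which has measure zero.
Hence $\Delta\psi^2=4|\nabla\psi|^2$ almost everywhere.
The growth bound excludes boundary terms at the vertex and at
infinity. Integrating by parts twice, we obtain
\[
 \frac1\sigma\int_{\mathcal C}|\nabla\psi|^2\,\dd\gamma_\sigma
 =\frac1{4\sigma}\int_{\mathcal C}\Delta\psi^2\,\dd\gamma_\sigma
 =\int_{\mathcal C}(\sigma r^2-m)\psi^2\,\dd\gamma_\sigma.
\]
Lemma~\ref{id:lsi} now shows that~\eqref{id:p-derivative} is
nonpositive.
\end{proof}

For a smooth CR function $f$ and $b\ge1$, define
\begin{equation}\label{id:norms}
 \|f\|_{(b)}^2\coloneqq\sum_\lambda
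 \frac{(m)_\lambda}{(b)_\lambda}\|f_\lambda\|^2.
\end{equation}
For $b=1$, $m$, and $m+1$, the coefficients in this sum are
$N(\lambda)$, $1$, and $(1+\lambda/m)^{-1}$, respectively.

\begin{proposition}[Multiplication inequality]\label{id:product}
For smooth CR functions $h,f$ and real numbers $a,b\ge1$,
\begin{equation}\label{id:product-formula}
 \|hf\|_{(a+b)}\le\|h\|_{(a)}\|f\|_{(b)}.
\end{equation}
If equality holds and $h_0f_0\ne0$, then $f=f_0(1-\ell)^{-b}$ for
some $\ell\in\cO_1$ with $\max_M|\ell|<1$.
\end{proposition}
\begin{proof}
\emph{Step 1: express the norms as averages of Gaussian norms.}
For $s,t>0$, define holomorphic functions on $\mathcal C$ by
\[
 H_s\coloneqq\sum_\lambda\frac{(sr)^\lambda}{(a)_\lambda}h_\lambda,
 \qquad
 F_t\coloneqq\sum_\lambda\frac{(tr)^\lambda}{(b)_\lambda}f_\lambda.
\]
They have exponential growth. This follows from~\eqref{id:gap},
the rapid convergence of~\eqref{id:expansion}, and the bounds
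$x^\lambda\le\Gamma(\lambda+1)e^x$ and
$(a)_\lambda,(b)_\lambda\ge\Gamma(\lambda+1)$.

Let $\mathbb E$ denote integration over $(s,t)\in(0,\infty)^2$
with density $s^{a-1}t^{b-1}e^{-s-t}/(\Gamma(a)\Gamma(b))$. Then
\begin{equation}\label{id:gamma}
 \mathbb E(s^\lambda t^\nu)=(a)_\lambda(b)_\nu,\qquad
 \mathbb E(s+t)^\lambda=(a+b)_\lambda.
\end{equation}
Orthogonality and~\eqref{id:moments} give
\begin{equation}\label{id:average}
 \mathbb E\Bigl[\int|H_s|^2\,\dd\gamma_s\int|F_t|^2\,\dd\gamma_t\Bigr]
 =\|h\|_{(a)}^2\|f\|_{(b)}^2.
\end{equation}

\emph{Step 2: estimate the product.}
Write $H_sF_t=\sum_\lambda r^\lambda w_\lambda(s,t)$, where
$w_\lambda(s,t)\in\cO_\lambda$ is the finite sum
\[
 w_\lambda(s,t)=\sum_{\nu+\nu'=\lambda}
 \frac{s^\nu t^{\nu'}}{(a)_\nu(b)_{\nu'}}h_\nu f_{\nu'}.
\]
By~\eqref{id:gamma}, $\mathbb Ew_\lambda=(hf)_\lambda$.
The Cauchy--Schwarz inequality and~\eqref{id:gamma} yield
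\[
 \|(hf)_\lambda\|^2\le(a+b)_\lambda\,
 \mathbb E\bigl[(s+t)^{-\lambda}\|w_\lambda\|^2\bigr].
\]
Multiply by $(m)_\lambda/(a+b)_\lambda$, sum over $\lambda$, and
use~\eqref{id:moments}. This gives
\begin{equation}\label{id:product-average}
 \|hf\|_{(a+b)}^2\le\mathbb E\int|H_sF_t|^2\,\dd\gamma_{s+t}.
\end{equation}
For fixed $s,t$, take the conjugate exponents $p=(s+t)/s$ and
$q=(s+t)/t$. H\"older's inequality and Lemma~\ref{id:hyper} give
\begin{equation}\label{id:holder}
\begin{split}
 \int|H_sF_t|^2\,\dd\gamma_{s+t}
 &\le\Bigl(\int|H_s|^{2p}\,\dd\gamma_{ps}\Bigr)^{1/p}
     \Bigl(\int|F_t|^{2q}\,\dd\gamma_{qt}\Bigr)^{1/q}\\
 &\le\int|H_s|^2\,\dd\gamma_s\int|F_t|^2\,\dd\gamma_t.
\end{split}
\end{equation}
Together, \eqref{id:average}--\eqref{id:holder}
prove~\eqref{id:product-formula}.

\emph{Step 3: the equality case.}
Normalize $h_0=f_0=1$.Equality in~\eqref{id:product-formula} forces equality in H\"older's
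inequality for almost every $(s,t)$. For these pairs, $|H_s|^{1/s}$
and $|F_t|^{1/t}$ are proportional. Both tend to $1$ at the vertex,
so they are equal. By continuity this holds for all $s,t>0$.
In particular, $|F_t|^{1/t}$ is independent of $t$, that is,
\[
 |F_1(tr,x)|=|F_1(r,x)|^t.
\]
For small $r$, the principal logarithm $L=\log F_1$ is holomorphic.
For $0<t<1$, the holomorphic function $L(tr,x)-tL(r,x)$ has zero
real part and tends to zero at the vertex. It therefore vanishes.
Hence $L=r\ell$ with $\ell\in\cO_1$, and $F_1=e^{r\ell}$ on
$\mathcal C$ by unique continuation. Comparing weights gives
$f=\sum_{k\ge0}(b)_k\ell^k/k!$. This series converges uniformly,
and $(b)_k\ge k!$. Thus $\max|\ell|<1$ and $f=(1-\ell)^{-b}$.
\end{proof}

\subsection{The comparison inequality}
Let $u=\varphi+\bar\varphi\in\PH$ satisfy $\int e^u=1$.
Set $f\coloneqq e^\varphi$, so that $|f|^2=e^u$ and $\|f\|=1$.
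Let $\mu_\lambda$ be the orthogonal projection of $e^u$ onto
$\cO_\lambda$. Define
\begin{equation}\label{id:XY}
 \cX\coloneqq\frac1m\sum_\lambda\lambda\|f_\lambda\|^2,\qquad
 \cY\coloneqq\sum_{\lambda>0}\frac{\|\mu_\lambda\|^2}{N(\lambda)}.
\end{equation}
Note that $\cX=0$ only if $u=0$. Since $Df=fD\varphi$, we also have
\begin{equation}\label{id:chain-rule}
 \cX=\frac1m\langle Df,f\rangle=\frac1m\int(D\varphi)\,e^u
 =\sum_{\lambda>0}\frac\lambda m\langle\varphi_\lambda,\mu_\lambda\rangle.
\end{equation}

\begin{proposition}[Comparison inequality]\label{id:main}
Every $u\in\PH$ with $\int e^u=1$ satisfies $\cY\le\cX$.
If equality holds, then either $u=0$, or $M$ is the standard sphere
and
\begin{equation}\label{id:bubble}
 e^{u(\zeta)}=\frac{(1-|w|^2)^m}{|1-\zeta\cdot\bar w|^{2m}}
 \qquad\text{for some }w\in\C^m,\ |w|<1.
\end{equation}
\end{proposition}
\begin{proof}
The function $h=\sum_\lambda\mu_\lambda/N(\lambda)$ is smooth and CR,
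and $h_0=1$. By~\eqref{id:norms} and~\eqref{id:XY},
\[
 \langle hf,f\rangle=\int h\,e^u=1+\cY=\|h\|_{(1)}^2.
\]
Apply the Cauchy--Schwarz inequality, and then
Proposition~\ref{id:product} with $a=1$ and $b=m$:
\[
 1+\cY\le\|hf\|_{(m+1)}
 \Bigl(\sum_\lambda\bigl(1+\tfrac\lambda m\bigr)\|f_\lambda\|^2\Bigr)^{1/2}
 \le(1+\cY)^{1/2}(1+\cX)^{1/2}.
\]
This proves $\cY\le\cX$.

If $\cY=\cX$, equality holds in~\eqref{id:product-formula}.
Weights are nonnegative and add under multiplication, so
$f_0=e^{\varphi_0}\ne0$. Hence $f=f_0(1-\ell)^{-m}$ with
$\ell\in\cO_1$. By~\eqref{id:gap}, either $\ell=0$, or $M$ is the
sphere and $\ell=\zeta\cdot\bar w$ with $|w|<1$.
The condition $\|f\|=1$ determines $|f_0|$.
\end{proof}

\section{Rigidity from the comparison inequality}\label{sec:rigidity}

We first treat the mean field equation, for which a lower Ricci
bound suffices.

\begin{theorem}\label{rig:mean-field}
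Let $M^{2n+1}$ be a closed connected Sasakian manifold with
$\Ric_g\ge2n\,g$, and let $u$ solve~\eqref{intro:equation} with
$\tau\ge1$. Then either $u=0$, or $\tau=1$, $M$ is the standard
sphere, and $u$ is given by~\eqref{id:bubble}.
\end{theorem}
\begin{proof}
Integration of~\eqref{intro:equation} gives $\int e^u=1$.
By~\eqref{id:spectrum}, its projection onto $\cO_\lambda$,
$\lambda>0$, reads
\[
 \tau\,\frac\lambda m\,\varphi_\lambda=\frac{\mu_\lambda}{N(\lambda)}.
\]
Substitution into~\eqref{id:chain-rule} shows that every solution,
for any value of $\tau$, satisfies
\begin{equation}\label{rig:identity}
 \cY=\tau\cX.
\end{equation}
If $\tau>1$, Proposition~\ref{id:main} forces $\cX=0$.
If $\tau=1$, its equality case applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:rigidity}]
We use two published facts. First, for $\theta=e^\Upsilon\theta_0$
with $\Upsilon\in\PH$,
\begin{equation}\label{rig:transformation}
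 e^{m\Upsilon}Q'_\theta
 =Q'_{\theta_0}+P'_{\theta_0}\Upsilon+\tfrac12P_{\theta_0}(\Upsilon^2).
\end{equation}
Here $P_{\theta_0}$ is the critical CR GJMS operator, which is
formally self-adjoint and annihilates $\PH$.
See~\cite{CaseYang} for $n=1$ and~\cite{Hirachi,CaseGover} for all
$n$; the normalizations of $Q'$ in these papers agree up to a
constant factor. Second, on a Sasaki--Einstein manifold,
$Q'_{\theta_0}$ is a positive dimensional constant $q_n$, and
\begin{equation}\label{rig:factorization}
 P'_{\theta_0}=\frac{q_n}{n!}\,\cL(\cL+1)\cdots(\cL+n)
 =m\,q_n\cP\qquad\text{on }\PH.
\end{equation}
This factorization is due to Case--Gover~\cite{CaseGover} and
Takeuchi~\cite{Takeuchi}, and to~\cite{BFM} on the sphere.

We have $\theta\wedge(\dd\theta)^n
=e^{m\Upsilon}\theta_0\wedge(\dd\theta_0)^n$, and the last term
of~\eqref{rig:transformation} is orthogonal to $\PH$.
Thus~\eqref{intro:constant} becomes
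\[
 q_n\bigl(1+\cP(m\Upsilon)\bigr)=\Lambda\,\Pi(e^{m\Upsilon}).
\]
Integration shows that $\Lambda>0$. Hence
$u=m\Upsilon+\log(\Lambda/q_n)$ solves~\eqref{intro:equation}
with $\tau=1$, and Theorem~\ref{rig:mean-field} applies.
On the sphere, $(1-|w|^2)|1-\zeta\cdot\bar w|^{-2}\theta_0$ is the
pullback of $\theta_0$ by an automorphism of the ball sending $w$
to $0$. This completes the proof.
\end{proof}

For the sphere, the next corollary is the main inequality
of~\cite{BFM}.

\begin{corollary}[Sharp Beckner--Onofri inequality]\label{rig:onofri}
Let $M$ be as in Theorem~\ref{rig:mean-field}. Then
\begin{equation}\label{rig:onofri-formula}
 \log\int e^u\le\frac12\int u\,\cP u+\int u
 \qquad\text{for all }u\in\PH.
\end{equation}
Equality forces $u$ to be constant or, on the sphere, to differ by
a constant from a function in~\eqref{id:bubble}.
\end{corollary}
\begin{proof}
Let $u_t=e^{-t\cL}u+c(t)$, with $c(t)$ chosen so that
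$\int e^{u_t}=1$. In the notation of~\eqref{id:XY} for $u_t$, put
$\mathcal Z=\sum_\lambda(\lambda/m)^2N(\lambda)\|\varphi_\lambda\|^2$.
Adding constants does not change $\cJ_1$, so
\eqref{id:spectrum} and~\eqref{id:chain-rule} give
\[
 -\frac{\dd}{\dd t}\cJ_1(u_t)
 =\int(\cP u_t-e^{u_t})\,\cL u_t=2m(\mathcal Z-\cX).
\]
By~\eqref{id:chain-rule} and Proposition~\ref{id:main},
$\cX^2\le\cY\mathcal Z\le\cX\mathcal Z$. Thus $\cX\le\mathcal Z$,
and $\cJ_1(u_t)$ is nonincreasing. It tends to zero as $t\to\infty$,
which proves~\eqref{rig:onofri-formula}. A function attaining equality
is a critical point of $\cJ_1$, so Theorem~\ref{rig:mean-field}
applies.
\end{proof}

For the remaining results we need to treat weak solutions on the
sphere. There $\cO_k$ consists of the homogeneous holomorphic
polynomials of degree $k$. We recall from~\cite{Rudin} that
\begin{equation}\label{rig:sphere-formulas}
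 \|\zeta^\alpha\|^2=\frac{n!\,\alpha!}{(n+|\alpha|)!},\qquad
 \text{the projection onto }\cO_k\text{ has kernel }
 N(k)(\zeta\cdot\bar\eta)^k.
\end{equation}

\begin{lemma}[Regularity]\label{rig:regularity}
Let $\tau>0$ and $K\in C^\infty(\Sph^{2n+1})$. Suppose that
$u=\Pi u\in L^2$ is real, that $e^u\in L^2$, and that
$\tau\cP u+1=\Pi(Ke^u)$ in distributions. Then $u$ is smooth.
\end{lemma}
\begin{proof}
The projection $\Pi$ commutes with $\Delta_g$, so it is bounded on
the ordinary Sobolev spaces $H^s$. On $\cO_k$ and its conjugate,
$-\Delta_g=k(k+2n)$, while $\cP\ge k^m/m!$. Hence $e^u\in H^s$
implies $u\in H^{s+m}$. If $s>(2n+1)/2$, in particular if $s\ge m$,
then $u\in H^s$ implies $e^u\in H^s$. Start at $s=0$ and iterate.
\end{proof}

Let $\Hn=\C^n\times\R$ be the Heisenberg group, with product
$(z,t)(z',t')=(z+z',t+t'+2\Im z\cdot\bar z')$, gauge
$|(z,t)|=(|z|^4+t^2)^{1/4}$, and dilations
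$(z,t)\mapsto(Rz,R^2t)$.

\begin{corollary}[Liouville theorem on $\Hn$]\label{rig:heisenberg}
Let $U$ be real and measurable, with $e^U\in L^1(\Hn)$.
Suppose that, for constants $\kappa>0$ and $c$,
\begin{equation}\label{rig:integral-equation}
 U(x)=c+\kappa\int_{\Hn}\log\frac{1+|y|}{|y^{-1}x|}\,e^{U(y)}\,\dd y
 \qquad\text{almost everywhere}.
\end{equation}
Then $\kappa\int e^U\dd y=4m$. Up to a left translation, a dilation,
and an additive constant,
\[
 U=-m\log\omega,\qquad \omega(z,t)\coloneqq(1+|z|^2)^2+t^2.
\]
\end{corollary}
\begin{proof}
After adding a constant to $U$ and changing $\kappa$ and $c$, we may
assume that $\dd\nu=e^U\dd x$ is a probability measure.
Write $\varrho(x,y)=|y^{-1}x|$.

\emph{Step 1: local regularity.}
We use the argument of Brezis--Merle~\cite{BrezisMerle}.
Fix $q>1$ and a gauge ball $B$ so small that
$\delta\coloneqq q\kappa\nu(B)<1$. On the concentric ball of half
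the radius, the complement of $B$ contributes a bounded function
to~\eqref{rig:integral-equation}. There Jensen's inequality gives
\[
 e^{qU(x)}\le C\int_B\varrho(x,y)^{-\delta}\,\dd\nu(y).
\]
The right side is locally integrable, so $e^U\in L^q_{\rm loc}$ for
all $q<\infty$. The Euclidean gradient of $\log\varrho$ in $x$ is
$O(\varrho^{-2})$ on bounded sets, and is bounded when $x$ is bounded
and $y$ is large. Since $2$ is less than the homogeneous dimension
$2m$, it follows that $U\in C^1$ and
that~\eqref{rig:integral-equation} can be differentiated under the
integral.

\emph{Step 2: the value of $\kappa$.}
Let $W$ be the generator of the dilations. It is a contact vector
field with $\dv W=2m$ and $(W_x+W_y)\log\varrho=1$.
Cutting off its contact Hamiltonian gives a compactly supported
contact field $V$ that equals $W$ near the origin.

We claim that $(V_x+V_y)\log\varrho$ is bounded. Only nearby points
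in a compact set need attention. Let $\Phi_s$ be the flow of $V$, and
let $(\dot z,\dot t)$ be the derivative of
$\Phi_s(y)^{-1}\Phi_s(x)$ at $s=0$. It vanishes when $x=y$.
Since $\Phi_s$ preserves the contact distribution, the horizontal
$x$-derivatives of $\dot t$ also vanish there. Taylor's formula gives
$\dot z=O(\varrho)$ and $\dot t=O(\varrho^2)$, proving the claim.

Let $V^R$ be the pushforward of $V$ under dilation by $R$.
By scaling, $\dv V^R$ and $(V^R_x+V^R_y)\log\varrho$ are bounded
uniformly in $R$. The symmetry of $\varrho$ gives
\[
 0=\int\dv(e^UV^R)\,\dd x
 =\int\dv V^R\,\dd\nu
 -\frac\kappa2\iint(V^R_x+V^R_y)\log\varrho\;\dd\nu\,\dd\nu.
\]
Letting $R\to\infty$, we find $\kappa=4m$ by dominated convergence.

\emph{Step 3: transfer to the sphere.}
Let $\zeta,\eta$ be the images of $x,y$ under the Cayley transform.
The spherical measure corresponds to $c_n\omega^{-m}\dd x$, and
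\[
 |1-\zeta\cdot\bar\eta|=2\varrho(x,y)^2\,\omega(x)^{-1/2}\omega(y)^{-1/2};
\]
see~\cite{BFM,FL}. Set $u=U+m\log\omega-\log c_n$, so $\int e^u=1$.
The function $\log\omega(y)-4\log(1+|y|)$ is bounded.
Hence~\eqref{rig:integral-equation}, with $\kappa=4m$, becomes
\[
 u(\zeta)=c'-2m\int_{\Sph^{2n+1}}\log|1-\zeta\cdot\bar\eta|\;e^{u(\eta)}.
\]
The Jensen argument of Step 1 now applies at every point of the
sphere and gives $e^u\in L^2$. Expanding the logarithm and
using~\eqref{rig:sphere-formulas}, we obtain
\[
 u=c'+2\Re\sum_{k\ge1}\frac m{kN(k)}\mu_k.
\]
By~\eqref{id:spectrum} and Lemma~\ref{rig:regularity}, $u$ is a smooth
solution of~\eqref{intro:equation} with $\tau=1$. It is therefore
given by~\eqref{id:bubble}. Under the Cayley transform, translations
and dilations generate a group of automorphisms that acts transitively
on the ball. We may thus arrange $w=0$.
\end{proof}

\section{The threshold on the sphere}\label{sec:threshold}

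From now on, $M=\Sph^{2n+1}$. We call $u$ \emph{balanced} if
$\int\zeta\,e^u=0$. We first improve Proposition~\ref{id:main} for
balanced functions. We then show that solutions with $\tau\ne1$ are
balanced. A coercivity estimate finally converts rigidity into the
inequality~\eqref{intro:aubin}.

\subsection{The comparison inequality for balanced functions}

\begin{proposition}\label{sph:improved}
If $u\in\PH$ is balanced and $\int e^u=1$, then
\[
 \cX\ge\Bigl(1+\frac1\chi\Bigr)\cY,
\]
where $\chi$ is the largest eigenvalue of the matrix
$\bigl(\int\zeta_i\bar\zeta_je^u\bigr)_{i,j}$.
Moreover, $0<\chi<1$.
\end{proposition}
\begin{proof}
The matrix is positive definite, has size $m\ge2$, and has trace one.
Thus $0<\chi<1$.

Let $\mathcal H$ be the $L^2$ closure of the holomorphic polynomials.
For a word $I=(i_1,\dots,i_l)$ of length $|I|=l\ge0$ in the letters
$1,\dots,m$, set $\zeta_I=\zeta_{i_1}\cdots\zeta_{i_l}$.
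Let $S_I$ be multiplication by $\zeta_I$ on $\mathcal H$.
By~\eqref{rig:sphere-formulas}, $S_j^*=(k+n)^{-1}\partial_j$ on
$\cO_k$. Hence, on $\cO_k$,
\[
 \sum_jS_jS_j^*=\frac k{k+n}=\frac{N(k-1)}{N(k)},\qquad
 \sum_IS_IS_I^*=\sum_{l=0}^k\frac{N(k-l)}{N(k)}=1+\frac km.
\]
Also, $\sum_{|I|=l}\zeta_I\bar\eta_I=(\zeta\cdot\bar\eta)^l$.
With $f=e^\varphi$, these formulas and~\eqref{rig:sphere-formulas}
give
\begin{equation}\label{sph:sums}
 \sum_I\|S_I^*f\|^2=1+\cX,\qquad
 \sum_{|I|\ge1}\Bigl|\int\zeta_I\,e^u\Bigr|^2=\cY.
\end{equation}

Because $u$ is balanced, the vectors $\zeta_1f,\dots,\zeta_mf$ are
orthogonal to the unit vector $f$. Their Gram matrix has norm $\chi$.
Therefore every $\psi\in\mathcal H$ satisfies
\[
 \|\psi\|^2\ge|\langle\psi,f\rangle|^2
 +\frac1\chi\sum_j|\langle\psi,\zeta_jf\rangle|^2.
\]
For $\psi=S_I^*f$, the inner products are $\int\bar\zeta_Ie^u$ and
$\int\bar\zeta_I\bar\zeta_je^u$. Summing over all words and
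using~\eqref{sph:sums}, we get $1+\cX\ge1+\cY+\cY/\chi$.
\end{proof}

\subsection{A Kazdan--Warner identity}
As in~\cite{CY87}, we allow for the Lagrange multiplier of the
balancing constraint. We extend $\varphi$ holomorphically to the ball.

\begin{lemma}\label{sph:KW}
Let $c\in\R$ and $K=1+2c\Re\zeta_1$. Suppose that
$u=\varphi+\bar\varphi\in\PH$ solves $\tau\cP u+1=\Pi(Ke^u)$.
Then $\beta\coloneqq\Re\partial_1\varphi(0)$ satisfies
\begin{equation}\label{sph:KW-formulas}
 \frac\tau m\beta=\int(\Re\zeta_1)Ke^u,\qquad
 (1-\tau)\beta+c\int\Re(1-\zeta_1^2)\,e^u=0.
\end{equation}
\end{lemma}
\begin{proof}
Let $\langle\cdot,\cdot\rangle_{(1)}$ be the inner product of
$\|\cdot\|_{(1)}$. By~\eqref{rig:sphere-formulas},
$\|\zeta^\alpha\|_{(1)}^2=\alpha!/|\alpha|!$.
For every smooth CR function $\psi$, we have
\begin{equation}\label{sph:weak}
 \int\psi\,Ke^u=\psi(0)+\frac\tau m\langle\psi,D\varphi\rangle_{(1)},
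 \qquad
 \langle\zeta_1\psi,D\varphi\rangle_{(1)}
 =\langle\psi,\partial_1\varphi\rangle_{(1)}.
\end{equation}
The first formula is the equation, by~\eqref{id:spectrum}.
The second is checked on monomials. Together they give
$\int\zeta_1Ke^u=\frac\tau m\overline{\partial_1\varphi(0)}$,
which proves the first identity in~\eqref{sph:KW-formulas}.

The real vector field $V(\zeta)=e_1-\zeta_1\zeta$ is tangent to the
sphere, where its divergence is $-2m\Re\zeta_1$. Moreover,
$Vu=2\Re(\partial_1\varphi-\zeta_1D\varphi)$ and
$VK=2c\Re(1-\zeta_1^2)$. The divergence theorem for $Ke^uV$ gives
\[
 c\int\Re(1-\zeta_1^2)\,e^u
 +\Re\int\bigl(\partial_1\varphi-\zeta_1(D\varphi+m)\bigr)Ke^u=0.
\]
By~\eqref{sph:weak}, the second term equals
\[
 \beta+\frac\tau m\Re\Bigl(
 \langle\partial_1\varphi,D\varphi\rangle_{(1)}
 -\langle D\varphi+m,\partial_1\varphi\rangle_{(1)}\Bigr)
 =(1-\tau)\beta.\qedhere
\]
\end{proof}

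\subsection{Coercivity under the balancing constraint}
Let $\cD$ be the Hilbert space of holomorphic functions
$\varphi=\sum_{k\ge1}\varphi_k$ on the ball for which
\begin{equation}\label{sph:energy}
 \|\varphi\|_\cD^2\coloneqq\sum_{k\ge1}\frac kmN(k)\|\varphi_k\|^2<\infty.
\end{equation}
We identify $\varphi$ with $u=\varphi+\bar\varphi$. Then $\int u=0$
and $E(u)=\|\varphi\|_\cD^2$.

The embedding $\cD\subset L^2$ is compact by~\eqref{sph:energy}.
Corollary~\ref{rig:onofri} and Fatou's lemma give
$\int e^{qu}\le e^{q^2E(u)}$ on $\cD$ for every real $q$.
By Vitali's theorem, $u\mapsto e^u$ takes weakly convergent sequences
in $\cD$ to strongly convergent sequences in each $L^q$, $q<\infty$.
It follows that
\begin{equation}\label{sph:compactness}
 u\mapsto\log\int e^u\quad
 \text{is $C^2$ and weakly continuous on $\cD$, with compact gradient}.
\end{equation}
Here weak continuity is understood sequentially.

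The next estimate is of the type introduced by Aubin~\cite{Aubin};
compare also~\cite{BFM}. Since cutoffs destroy pluriharmonicity,
we localize the reproducing kernel instead of the function.

\begin{lemma}\label{sph:aubin}
There is a constant $C_n$ such that
$\log\int e^u\le\frac12E(u)+C_n$ for every balanced $u\in\cD$.
\end{lemma}
\begin{proof}
Let $\Omega_1,\Omega_2$ be disjoint closed subsets of the sphere.
We first show that
\begin{equation}\label{sph:two-sets}
 \int_{\Omega_1}e^u\int_{\Omega_2}e^u
 \le C(\Omega_1,\Omega_2)\,e^{E(u)}\qquad\text{for all }u\in\cD.
\end{equation}
By~\eqref{rig:sphere-formulas}, the reproducing kernel of $\cD$ is
$G_w(z)=-m\log(1-z\cdot\bar w)$. In the Hilbert space
$\bigoplus_{j\ge0}\cD^{\otimes j}$, the vectors
$\operatorname{Exp}\varphi=\bigoplus_j\varphi^{\otimes j}/\sqrt{j!}$
satisfy
$\langle\operatorname{Exp}\varphi,\operatorname{Exp}\psi\rangle
=e^{\langle\varphi,\psi\rangle_\cD}$.
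For $0<\rho<1$, we therefore have
\[
 e^{\varphi(\rho\zeta)+\varphi(\rho\eta)}
 =\bigl\langle\operatorname{Exp}\varphi,
   \operatorname{Exp}(G_{\rho\zeta}+G_{\rho\eta})\bigr\rangle.
\]
Put $k_\rho(\zeta,\eta)=(1-\rho^2\zeta\cdot\bar\eta)^{-m}$.
For $\Psi\in L^2(\Omega_1\times\Omega_2)$, extended by zero,
the Cauchy--Schwarz inequality gives
\begin{equation}\label{sph:four-kernels}
\begin{split}
 &\Bigl|\iint e^{\varphi(\rho\zeta)+\varphi(\rho\eta)}\,
       \overline{\Psi(\zeta,\eta)}\Bigr|^2\\
 &\quad\le e^{E(u)}\iiiint
 k_\rho(\zeta,\zeta')k_\rho(\eta,\eta')\,
 k_\rho(\zeta,\eta')k_\rho(\eta,\zeta')\,
 \Psi(\zeta',\eta')\overline{\Psi(\zeta,\eta)}.
\end{split}
\end{equation}
The operator with kernel $k_\rho$ equals $\rho^{2k}$ on $\cO_k$ and
vanishes on $\mathcal H^\perp$. Thus the first two factors form the
kernel of a contraction on $L^2(M\times M)$.

On a neighborhood of $\Omega_1\times\Omega_2$ in $\C^{2m}$, the
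function $\Re\zeta\cdot\bar\eta$ is bounded above by a constant less
than one. Hence, on the support of the integrand, the product of
the last two kernel factors agrees with a smooth function on
$\C^{4m}$ whose support and derivatives are bounded uniformly in
$\rho$. Its Fourier transform is bounded in $L^1$.
Each Fourier mode is a unimodular function of $(\zeta,\eta)$ times a
unimodular function of $(\zeta',\eta')$. The fourfold integral
in~\eqref{sph:four-kernels} is therefore at most $C\|\Psi\|_{L^2}^2$.
Duality and Fatou's lemma, as $\rho\uparrow1$,
prove~\eqref{sph:two-sets}.

Now cover the sphere by $J$ closed sets of Euclidean diameter at most
$1/4$, and consider the probability density $e^u/\int e^u$.
One of the sets, $\Omega_1$, has mass at least $1/J$.
Choose $\zeta_0\in\Omega_1$. Since $u$ is balanced, the region
\[
 \{\Re\zeta\cdot\bar\zeta_0\le1/2\}=\{|\zeta-\zeta_0|\ge1\}
\]
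has mass at least $1/3$. Some set $\Omega_2$ of the cover meets this
region and has mass at least $1/(3J)$. It is disjoint from $\Omega_1$.
There are finitely many such pairs, so~\eqref{sph:two-sets} gives
$(\int e^u)^2\le Ce^{E(u)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:threshold}]
Let $u$ solve~\eqref{intro:equation}, with $\tau\ge1/2$ and
$\tau\ne1$. Apply Lemma~\ref{sph:KW}, with $c=0$, in every system of
unitary coordinates. This shows that $u$ is balanced.
Proposition~\ref{sph:improved} and~\eqref{rig:identity} give
$\cX\ge\tau(1+1/\chi)\cX$. Since $\tau(1+1/\chi)>1$, we conclude that
$\cX=0$ and $u=0$.

Next, let $1/2\le\tau<1$, and suppose that $u$ minimizes $\cJ_\tau$
among the balanced elements of $\cD$. We claim that $u$ is constant.
Add a constant so that $\int e^u=1$. The constraint is a submersion,
because $\int v^2e^u>0$ for every nonzero real linear function $v$.
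The Lagrange multiplier rule, followed by a unitary rotation, gives
\[
 \tau\cP u+1=\Pi\bigl((1+2c\Re\zeta_1)e^u\bigr)
\]
for some $c\in\R$. By Lemma~\ref{rig:regularity}, $u$ is smooth.
Eliminate $\beta$ from~\eqref{sph:KW-formulas} and use the constraint:
\[
 c\Bigl[\frac{2m(1-\tau)}\tau\int(\Re\zeta_1)^2e^u
 +\int\Re(1-\zeta_1^2)\,e^u\Bigr]=0.
\]
The bracket is positive, so $c=0$. The first part of the proof now
shows that $u$ is constant.

For $1/2<\tau<1$, a constrained minimizer exists. Indeed, the
constraint is preserved under weak limits, and
Lemma~\ref{sph:aubin} and~\eqref{sph:compactness} give coercivity
and lower semicontinuity. By the claim, the minimum is zero.
Letting $\tau\downarrow1/2$ proves~\eqref{intro:aubin}, and also its
extension to $\cD$. A function attaining equality is a constrained
minimizer for $\tau=1/2$, so it too is constant.
\end{proof}

\section{Nonuniqueness below the threshold}\label{sec:sharpness}

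We work in the closed subspace $\cD_{\rm ev}\subset\cD$ of functions
invariant under $\zeta\mapsto-\zeta$. All its elements are balanced.
The next lemma uses functions concentrating at two antipodal points.

\begin{lemma}\label{sharp:geometry}
If $0<\tau<1/2$, then $\cJ_\tau$ is unbounded below on the smooth
elements of $\cD_{\rm ev}$. If $\tau>1/(n+2)$, there is $\delta>0$
such that $\cJ_\tau\ge\delta E$ near zero in $\cD_{\rm ev}$.
\end{lemma}
\begin{proof}
For $0<t<1$, take $\varphi=-m\log(1-t\zeta_1^2)$.
Since $N(k)\|\zeta_1^k\|^2=1$, formula~\eqref{sph:energy} gives
\[
 E(u)=-2m\log(1-t^2)\le-2m\log(1-t).
\]
The reproducing kernel of $\mathcal H$ is $(1-z\cdot\bar w)^{-m}$.
Evaluating $f=e^\varphi$ at $\sqrt t\,e_1$, we find
\[
 \int e^u=\|f\|^2\ge(1-t)^m(1-t^2)^{-2m}\ge4^{-m}(1-t)^{-m}.
\]
Hence $\cJ_\tau(u)\le(1-2\tau)m\log(1-t)+m\log4$.
For $\tau<1/2$, this tends to $-\infty$ as $t\uparrow1$.

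Only degrees $k\ge2$ occur in $\cD_{\rm ev}$, and for these
$kN(k)/m\ge n+2$. Taylor's formula at zero therefore gives
\[
 \log\int e^u=\sum_k\|\varphi_k\|^2+o(E(u))
 \le\frac{E(u)}{n+2}+o(E(u)).
\]
This proves the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:sharpness}]
The first assertion is contained in Lemma~\ref{sharp:geometry}.
For the second, we use Struwe's monotonicity method in the form of
Jeanjean~\cite[Theorem~1.1]{Jeanjean}. Let $I_\sigma=A-\sigma B$ be
$C^1$ functionals on a Banach space, with $\sigma$ in an interval of
positive numbers. Assume that $B\ge0$ and that $A$ is coercive.
Suppose that, for two fixed points $v_0,v_1$ and every $\sigma$,
the minimax value $c_\sigma$ over paths from $v_0$ to $v_1$ exceeds
$\max\{I_\sigma(v_0),I_\sigma(v_1)\}$. Then, for almost every $\sigma$,
there is a bounded Palais--Smale sequence at level $c_\sigma$.

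Take $A=E$ and $B=\log\int e^u$ on $\cD_{\rm ev}$, so that
$I_\sigma=\sigma\cJ_{1/\sigma}$. Jensen's inequality gives $B\ge0$.
Fix $[\sigma_0,\sigma_1]\subset(2,n+2)$. By
Lemma~\ref{sharp:geometry}, we can choose $v_1$ with
$I_{\sigma_0}(v_1)<0$. With $v_0=0$, the same lemma gives
$c_\sigma>0$ throughout this interval.

The gradient of $A$ is twice the identity, and that of $B$ is compact
by~\eqref{sph:compactness}. Thus bounded Palais--Smale sequences have
convergent subsequences. For almost every $\sigma\in(2,n+2)$, we
obtain a critical point $u\in\cD_{\rm ev}$ with $I_\sigma(u)>0$.
In particular, $u$ is not constant. Since $u$ and $e^u$ are even,
the first variation vanishes in the odd directions as well.
Therefore $u-\log\int e^u$ solves~\eqref{intro:equation} with
$\tau=1/\sigma$. It is smooth by Lemma~\ref{rig:regularity}.
\end{proof}

\end{document}
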